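\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsthm,amssymb,amsmath,hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Om}{\Omega}
\newcommand{\bOm}{\overline{\Omega}}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Curvature estimates for the Steklov spectrum]{Curvature estimates for the whole Steklov spectrum of a convex domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a smooth bounded convex domain of $\R^n$ whose principal curvatures lie between $\kappa_->0$ and $\kappa_+$, we prove that every Steklov eigenvalue lies between $\kappa_-$ and $\kappa_+$ times the eigenvalue of the same rank of the unit ball. This extends to all ranks and all dimensions the bounds of Payne and of Xia and Xiong on the first positive eigenvalue. Equality at a single positive rank characterizes balls. The proof iterates an intertwining between the gradient and a family of weighted diffusion operators. It also gives the corresponding sharp estimates for the Laplacian of the boundary.
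\end{abstract}

\maketitle

\section{Introduction}
\label{sect:intro}

Let $\Om$ be a smooth bounded connected open subset of $\R^n$, $n\geq 2$, with boundary $\Sigma$ and outer unit normal $\nu$. The Steklov problem on $\Om$ reads
\[
\Delta u=0 \quad\mbox{in } \Om, \qquad \partial_\nu u=\sigma u \quad\mbox{on } \Sigma .
\]
Its eigenvalues, repeated according to multiplicity, form a sequence $0=\sigma_0(\Om)<\sigma_1(\Om)\leq\sigma_2(\Om)\leq\cdots$ tending to infinity. For the unit ball $\mathbb B$ they are the non-negative integers, and the eigenfunctions are the homogeneous harmonic polynomials. We refer to \cite{CGGS} for a survey. \smallskip

Few other spectra are explicit, so one looks for estimates in terms of the shape of $\Sigma$. Suppose that $\Om$ is convex, and let $\kappa_-$ and $\kappa_+$ be the minimum and the maximum over $\Sigma$ of the principal curvatures. In 1970, Payne \cite{Payne} proved for planar domains that
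\begin{equation}
\label{eq:payne}
\kappa_-\leq\sigma_1(\Om)\leq\kappa_+ .
\end{equation}
In higher dimension the upper bound follows from Brock's isoperimetric inequality \cite{Brock}, while the lower bound resisted for a long time. Escobar \cite{Es97} obtained it with a factor $1/2$ and conjectured the sharp form for manifolds of non-negative Ricci curvature \cite{Es99}. Xia and Xiong \cite{XX} proved it under non-negative sectional curvature, hence for Euclidean domains.

Less is known about higher eigenvalues. Xiong \cite{Xiong} obtained sharp lower bounds on every branch of the spectrum of rotationally symmetric manifolds, where the variables separate. Without symmetry, $\sigma_k(\Om)$ differs from the square root of the $k$th eigenvalue of $\Sigma$ by at most a geometric constant \cite{PS,CGH}, but this additive loss prevents a sharp comparison with the ball. To our knowledge, whether the ball is extremal at every rank has remained open for $n\geq3$. A sharp bound on the first eigenvalue need not extend in this way. For closed manifolds, the comparison of the whole spectrum with that of the round sphere was asked for in \cite{CM,Milman}. It holds on surfaces \cite{LWX,DGL}, but it fails under a Ricci lower bound in higher dimension \cite{Aryan,LWX}. \smallskip

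In this paper we settle the question for Euclidean domains, by showing that
\begin{equation}
\label{eq:main}
\kappa_-\,\sigma_k(\mathbb B)\leq\sigma_k(\Om)\leq\kappa_+\,\sigma_k(\mathbb B), \qquad k\geq1,
\end{equation}
in every dimension. The strategy comes from the work of Bonnefont and Joulin \cite{BJ} on one-dimensional diffusions. They differentiate the eigenvalue equation with a weight, recognize a new diffusion operator plus a potential, bound the potential from below or above, and start again. Each step shifts the rank, and the bounds on the successive potentials add up. In our setting the weights are the powers of one function $V$ vanishing on $\Sigma$, the potential is $-\nabla^2V$ at each step, and $V$ can be chosen so that this potential is controlled by the curvatures of $\Sigma$. The choice of $V$ and the first step are those of Xia and Xiong.

For the upper bound, the iteration can be run directly on harmonic polynomials. The lower bound meets an obstacle which is absent on the line. After $j$ steps the unknown is a symmetric trace-free tensor of order $j$, and the operators do not preserve this class. Forgetting the constraint costs $n^j$ orthogonality conditions, far more than the multiplicity of the eigenvalue $j$ of the ball. We therefore treat all the steps at once, through one elliptic system whose kernel corresponds to the harmonic polynomials of bounded degree.

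Several other ideas are borrowed. The system is built on the classical prolongation of an overdetermined equation, cf. \cite{BCEG}. We estimate its solution by the duality method of H\"ormander \cite{Hormander}, in the spirit of its matrix-valued versions \cite{Raufi,CE} and of the second-order argument of \cite{CFM}. A different ladder of first-order operators, specific to surfaces, is the main tool of Lin, Wang and Xu \cite{LWX}. \smallskip

Section \ref{sect:prelim} presents the intertwinings, together with the spectral and algebraic facts we need. In Section \ref{sect:main} we construct the weights, carry out the iteration in both directions and prove our main result, Theorem \ref{theo:main}, which includes the equality cases. Section \ref{sect:ex} gives some illustrations. In Section \ref{sect:boundary} we turn to the Laplacian of $\Sigma$.

\section{Preliminaries}
\label{sect:prelim}

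\subsection{Intertwinings}
We write $\partial_a=\partial/\partial x_a$. Tensors carry the Hilbert--Schmidt norm, and $\II$ denotes the second fundamental form of $\Sigma$, which is non-negative when $\Om$ is convex. A function $V\in C^\infty(\bOm)$ is called an \emph{admissible weight} if
\[
V>0 \quad\mbox{in } \Om, \qquad V=0 \quad\mbox{and}\quad \nabla V=-\nu \quad\mbox{on } \Sigma .
\]
For any smooth function $V$ we set $M_V=-\nabla^2V$. An admissible weight defines the diffusion operators
\[
\cL_jf=\frac1j\,V^{1-j}\dv(V^j\nabla f)=\frac1j\,V\Delta f+\nabla V\cdot\nabla f, \qquad j\geq1 .
\]
The operator $\cL_j$ is symmetric in $L^2(V^{j-1}dx)$, and $-\cL_jf=\partial_\nu f$ on $\Sigma$. If $u$ is harmonic, then
\begin{equation}
\label{eq:intert}
\nabla\cL_ju=(\cL_{j+1}-M_V)\nabla u ,
\end{equation}
where $\cL_{j+1}$ acts on each component. Indeed both sides equal $\nabla^2u\,\nabla V+\nabla^2V\,\nabla u$. This is our counterpart of the intertwining of \cite{BJ}. For the unit ball and $V=(1-|x|^2)/2$, the potential $M_V$ is the identity.

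We shall use \eqref{eq:intert} in an integrated form, valid for vector fields which are neither gradients nor divergence-free. Identities of this kind appear in \cite{Nguyen,QX}. For a vector field $\eta$, put $T(\eta)=\sum_{a,b}\partial_a\eta_b\,\partial_b\eta_a$.

\begin{lemma}
\label{lem:bochner}
Let $j\geq1$ be an integer, let $W\in C^\infty(\bOm)$ be positive in $\Om$, and let $\eta$ be a smooth vector field on $\bOm$. Set $\zeta=-W^{1-j}\dv(W^j\eta)$. If $W=0$ on $\Sigma$, then
\begin{equation}
\label{eq:bochner}
\int_\Om W^{j-1}\zeta^2=j\int_\Om W^jM_W(\eta,\eta)+\frac j{j+1}\int_\Om W^{j+1}\Big(\frac{(\dv\eta)^2}j+T(\eta)\Big).
\end{equation}
If instead $\Om$ is convex and $\eta\cdot\nu=0$ on $\Sigma$, then \eqref{eq:bochner} holds with $\geq$ in place of $=$.
\end{lemma}

\begin{proof}
Let $h=\eta\cdot\nabla W$ and $q=(\nabla_\eta\eta)\cdot\nabla W$, so that $\zeta=-W\dv\eta-jh$. In both cases the field $W^jh\,\eta$ has no flux through $\Sigma$, whence
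\[
j\int_\Om W^{j-1}h^2=\int_\Om W^j\big(M_W(\eta,\eta)-h\dv\eta-q\big).
\]
Expanding $\zeta^2$ and using this identity, we get
\[
\int_\Om W^{j-1}\zeta^2=\int_\Om W^{j+1}(\dv\eta)^2+j\int_\Om W^j\big(M_W(\eta,\eta)+h\dv\eta-q\big).
\]
The divergence theorem for the field $W^{j+1}\big((\dv\eta)\,\eta-\nabla_\eta\eta\big)$ gives
\[
(j+1)\int_\Om W^j(h\dv\eta-q)=\int_\Om W^{j+1}\big(T(\eta)-(\dv\eta)^2\big)+\beta ,
\]
where $\beta$ is the flux of this field. In the first case $\beta=0$. In the second one $\eta$ is tangent to $\Sigma$, so $-(\nabla_\eta\eta)\cdot\nu=\II(\eta,\eta)$ and $\beta\geq0$. The last two displays give the result.
\end{proof}

By summing over an orthonormal basis, the lemma extends to fields $\eta=(\eta_a)_{1\leq a\leq n}$ whose components take values in a Euclidean space, products being replaced by inner products.

The passage from $\Sigma$ to $\Om$ plays the role of the step $j=0$. It is provided by the following identities, on which the proof of Xia and Xiong \cite{XX} rests. Here $\nabla_\Sigma$ is the tangential gradient.

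\begin{lemma}
\label{lem:first}
If $V$ is an admissible weight and $u\in C^\infty(\bOm)$ is harmonic, then
\begin{align}
\label{eq:normal}
\int_\Sigma(\partial_\nu u)^2&=\int_\Om V|\nabla^2u|^2+\int_\Om M_V(\nabla u,\nabla u),\\
\label{eq:tangent}
\int_\Sigma|\nabla_\Sigma u|^2&=\int_\Om V|\nabla^2u|^2+\int_\Om\big(\tr M_V\,|\nabla u|^2-M_V(\nabla u,\nabla u)\big).
\end{align}
\end{lemma}

\begin{proof}
The field $V\,\nabla^2u\,\nabla u-(\nabla V\cdot\nabla u)\nabla u$ has divergence $V|\nabla^2u|^2+M_V(\nabla u,\nabla u)$, and its normal component on $\Sigma$ is $(\partial_\nu u)^2$. This proves \eqref{eq:normal}. Since $\Delta|\nabla u|^2=2|\nabla^2u|^2$, Green's formula for $V$ and $|\nabla u|^2$ reads
\[
\int_\Sigma|\nabla u|^2=\int_\Om\big(2V|\nabla^2u|^2+\tr M_V\,|\nabla u|^2\big).
\]
Subtracting \eqref{eq:normal} gives \eqref{eq:tangent}.
\end{proof}

\subsection{Spectral analysis}
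Denote the Dirichlet energy by $\cE(u)=\int_\Om|\nabla u|^2$. There are Steklov eigenfunctions $u_0,u_1,\ldots\in C^\infty(\bOm)$ whose traces form an orthonormal basis of $L^2(\Sigma)$, with $u_0$ constant. By the min-max principle, $\sigma_k(\Om)$ is at most the maximum of $\cE(u)/\int_\Sigma u^2$ over any space of smooth functions whose traces span a space of dimension at least $k+1$. In the other direction, expanding in eigenfunctions shows that
\begin{equation}
\label{eq:span}
\int_\Sigma(\partial_\nu u)^2\leq\sigma_k(\Om)\,\cE(u), \qquad u\in\mathrm{span}(u_1,\ldots,u_k).
\end{equation}

For $m\geq1$, let $\cH_{<m}$ be the space of harmonic polynomials on $\R^n$ of degree less than $m$. Its dimension is
\[
N_m=\binom{n+m-2}{n-1}+\binom{n+m-3}{n-1},
\]
and its elements are determined by their traces on $\Sigma$. With this notation,
\[
\sigma_k(\mathbb B)=m \quad\mbox{for}\quad N_m\leq k<N_{m+1}.
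\]
We also set
\[
\cE_m(u)=\min_{P\in\cH_{<m}}\cE(u-P).
\]
Thus $\cE_m(u)\leq\cE(u)$, with equality when $\nabla u$ is orthogonal to $\nabla\cH_{<m}$ in $L^2(\Om)$.

Given $\kappa>0$ and $y\in\Sigma$, let $B_y$ be the open ball of radius $1/\kappa$ centered at $y-\nu(y)/\kappa$. Our two geometric assumptions are the following:
\begin{itemize}
\item[$(\mathrm O_\kappa)$] $\Om$ is convex and $\Om\subset B_y$ for every $y\in\Sigma$;
\item[$(\mathrm I_\kappa)$] $B_y\subset\Om$ for every $y\in\Sigma$.
\end{itemize}
Blaschke's rolling theorem \cite{BS} states that a smooth bounded convex domain satisfies $(\mathrm O_\kappa)$ if all its principal curvatures are at least $\kappa$, and $(\mathrm I_\kappa)$ if they are all at most $\kappa$. Note that $(\mathrm I_\kappa)$ does not require convexity.

\subsection{Trace-free symmetric tensors}
We represent these tensors by polynomials in an auxiliary variable $v\in\R^n$, and write $d_a=\partial/\partial v_a$. Polynomials in $v$ carry the Fischer inner product. For this product the monomials are orthogonal, $|v^\gamma|^2=\gamma!$ for every multi-index $\gamma$, and $d_a$ is adjoint to the multiplication by $v_a$. Let $\HH_i$ be the space of harmonic polynomials in $v$ which are homogeneous of degree $i$, and define
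\[
\delta:\HH_{i+1}\to(\HH_i)^n, \qquad \delta Q=(d_aQ)_{1\leq a\leq n}.
\]
For $\eta\in(\HH_i)^n$, the adjoint $\delta^*\eta$ is the orthogonal projection of $v\cdot\eta=\sum_av_a\eta_a$ onto $\HH_{i+1}$. By Euler's identity, $\delta^*\delta=i+1$.

\begin{lemma}
\label{lem:algebra}
Let $i\geq1$ and $\eta\in(\HH_i)^n$. Put $p=\delta^*\eta$ and $t=\sum_ad_a\eta_a$. Then
\begin{equation}
\label{eq:alg1}
|\eta|^2\geq\frac{|p|^2}{i+1}+\frac{|t|^2}{n+i-1},
\end{equation}
\begin{equation}
\label{eq:alg2}
\sum_{a,b}\langle d_a\eta_b,d_b\eta_a\rangle\leq\frac i{i+1}\,|p|^2+\frac{|t|^2}{n+i-1}.
\end{equation}
\end{lemma}

\begin{proof}
Write $\eta=\delta p/(i+1)+\eta'$. Then $\delta^*\eta'=0$, so $|\eta|^2=|p|^2/(i+1)+|\eta'|^2$. As $p$ is harmonic, $t=\sum_ad_a\eta'_a$. As $t$ is homogeneous of degree $i-1$, we have $\sum_a|v_at|^2=(n+i-1)|t|^2$. Hence
\[
|t|^2=\sum_a\langle\eta_a',v_at\rangle\leq\sqrt{n+i-1}\;|\eta'|\,|t|,
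\]
which proves \eqref{eq:alg1}.

Next, $t$ is harmonic, $\Delta_v(v\cdot\eta)=2t$ and $\Delta_v(|v|^2t)=2(n+2i-2)t$. The multiplication by $|v|^2$ is adjoint to $\Delta_v$. We thus have the orthogonal decomposition $v\cdot\eta=p+|v|^2t/(n+2i-2)$, in which the last term has squared norm $2|t|^2/(n+2i-2)$. The relation $v_bd_a=d_av_b-\delta_{ab}$ now gives
\[
\sum_{a,b}\langle d_a\eta_b,d_b\eta_a\rangle=|v\cdot\eta|^2-|\eta|^2=|p|^2+\frac{2|t|^2}{n+2i-2}-|\eta|^2 .
\]
Inequality \eqref{eq:alg2} follows from \eqref{eq:alg1} and $n+2i-2\geq n+i-1$.
\end{proof}

\section{The main theorem}
\label{sect:main}

The proof of Theorem \ref{theo:main} needs two preparations. We first turn the geometric assumptions into bounds on the potential $M_V$, and then iterate the intertwining under such bounds.

\subsection{The weight of Xia and Xiong revisited}
The weight used in \cite{XX} is a smoothing of $\rho-\kappa\rho^2/2$, where $\rho$ is the distance to $\Sigma$. We modify it on a small set, which will give the equality cases.

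\begin{lemma}
\label{lem:weights}
Assume $(\mathrm O_\kappa)$ or $(\mathrm I_\kappa)$. There are an open ball $U\subset\Om$ and a number $\theta\geq0$ such that, for every $\varepsilon>0$, some admissible weight $V$ satisfies
\begin{itemize}
\item[$(i)$] $M_V\geq(\kappa-\varepsilon+\theta1_U)\,I$, in the case $(\mathrm O_\kappa)$;
\item[$(ii)$] $M_V\leq(\kappa+\varepsilon-\theta1_U)\,I$, in the case $(\mathrm I_\kappa)$.
\end{itemize}
One can take $\theta>0$ in $(i)$ if $\Om$ is not a ball of radius $1/\kappa$, and in $(ii)$ if $\Om$ contains a ball of radius larger than $1/\kappa$.
\end{lemma}

\begin{proof}
Let $R=1/\kappa$ and $\psi(t)=t-\kappa t^2/2$, which is increasing on $(-\infty,R]$. For $c\in\R^n$ and $r>0$, set
\[
q_{c,r}(x)=\frac\kappa2\big(r^2-|x-c|^2\big).
\]
Then $q_{c,r}+\kappa|x|^2/2$ is affine and $q_{c,R}(x)=\psi(R-|x-c|)$. Denote by $c(y)$ the center of $B_y$.

In case $(i)$, let $V_0=\inf_{y\in\Sigma}q_{c(y),R}$, so that $V_0+\kappa|x|^2/2$ is concave on $\R^n$. For $x\in\bOm$ we have $\rho(x)\leq R-|x-c(y)|$, with equality when $y$ is a point of $\Sigma$ nearest to $x$. Thus $V_0=\psi(\rho)$ on $\bOm$.

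Suppose that $\Om$ is not a ball of radius $R$. Then two of the balls $B_y$ are distinct, so the smallest closed ball containing $\bOm$ has radius $r<R$. Let $c$ be its center and $y$ a point where it touches $\Sigma$. At the point $y-t\nu(y)$ we have $q_{c,r}=\kappa rt+O(t^2)$ and $V_0=t+O(t^2)$, so $q_{c,r}<V_0$ somewhere in $\Om$. For small $\theta>0$, the function $\tilde q=(1+\theta/\kappa)q_{c,r}+\theta$ is therefore positive on $\bOm$ and smaller than $V_0$ on a closed ball $U'\subset\Om$. We replace $V_0$ by $\min(V_0,\tilde q)$. This preserves the concavity property and the positivity in $\Om$, changes nothing near $\Sigma$, and gives $M_{V_0}=(\kappa+\theta)I$ inside $U'$.

In case $(ii)$, let $V_0$ be the supremum of $q_{c,R}$ over the centers $c$ of the open balls of radius $R$ contained in $\Om$. Then $V_0+\kappa|x|^2/2$ is convex on $\R^n$. For these centers and $x\in\bOm$ we have $R-|x-c|\leq\min(\rho(x),R)$. Equality holds for $c=x$ if $\rho(x)\geq R$, and otherwise for $c=c(y)$ with $y$ nearest to $x$. Thus $V_0=\psi(\min(\rho,R))$ on $\bOm$.

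Suppose that $\Om$ contains a ball of center $c$ and radius $r>R$. Then $q_{c,r}\leq0$ on $\Sigma$ and $q_{c,r}(c)>R/2\geq V_0(c)$. For small $\theta>0$, the function $\tilde q=(1-\theta/\kappa)q_{c,r}-\theta$ is negative on $\Sigma$ and larger than $V_0$ on a closed ball $U'\subset\Om$. We replace $V_0$ by $\max(V_0,\tilde q)$, which gives $M_{V_0}=(\kappa-\theta)I$ inside $U'$.

When no replacement has been made, we take $\theta=0$ and any closed ball $U'\subset\Om$. It remains to smooth $V_0$. Choose $\rho_0>0$ such that $V_0$ is smooth and equal to $\psi(\rho)$ on the collar $\{\rho\leq3\rho_0\}$ of $\bOm$, and such that this collar does not meet $U'$. Let $\chi\in C^\infty(\bOm)$ equal $1$ on $\{\rho\leq\rho_0\}$ and $0$ on $\{\rho\geq2\rho_0\}$. If $V_s$ is a standard mollification of $V_0$ at scale $s$, set
\[
V=V_s+\chi\,(V_0-V_s).
\]
Mollification preserves the one-sided bounds on the Hessian. Moreover $V=V_0$ on $\{\rho\leq\rho_0\}$, and $\chi(V_0-V_s)\to0$ in $C^2(\{\rho\geq\rho_0\})$ as $s\to0$. For small $s$ the weight $V$ is admissible and satisfies the required bound, $U$ being the open ball concentric with $U'$ and of half its radius.
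\end{proof}

\subsection{Two key lemmas}
We begin with the upper estimate, where the steps can be taken one after the other.

\begin{lemma}
\label{lem:upper}
Let $V$ be an admissible weight with $M_V\leq\kappa I$, where $\kappa>0$. Every harmonic polynomial $P$ of degree at most $m$, $m\geq1$, satisfies
\[
\int_\Om V|\nabla^2P|^2\leq(m-1)\,\kappa\,\cE(P).
\]
\end{lemma}

\begin{proof}
We may assume that $P$ has degree $\ell\geq2$. Set $A_j=\int_\Om V^{j-1}|\nabla^jP|^2$, so that $A_1,\ldots,A_\ell>0$ and $A_{\ell+1}=0$. Let $1\leq j\leq\ell-1$. We apply \eqref{eq:bochner} to the gradients of the components of $\nabla^jP$, which are divergence-free. For $\zeta=-j\cL_j\nabla^jP$ this gives
\[
\int_\Om V^{j-1}|\zeta|^2\leq j\kappa A_{j+1}+\frac j{j+1}A_{j+2}.
\]
An integration by parts shows that $A_{j+1}=\int_\Om V^{j-1}\langle\zeta,\nabla^jP\rangle$. By the Cauchy--Schwarz inequality, the ratios $r_j=A_{j+1}/(jA_j)$ then satisfy $r_j\leq\kappa+r_{j+1}$. Since $r_\ell=0$, we obtain $r_1\leq(\ell-1)\kappa$.
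\end{proof}

The reverse estimate is the heart of the paper.

\begin{lemma}
\label{lem:lower}
Assume that $\Om$ is convex, and let $V$ be an admissible weight with $M_V\geq\kappa I$, where $\kappa>0$. For every $m\geq1$ and every harmonic $u\in C^\infty(\bOm)$,
\[
\int_\Om V|\nabla^2u|^2\geq(m-1)\,\kappa\,\cE_m(u).
\]
\end{lemma}

\begin{proof}
We may assume $m\geq2$. It is enough to prove the inequality with $V$ replaced by $W=V+\varepsilon$, where $\varepsilon>0$ is arbitrary. The function $W$ is positive on $\bOm$ and $M_W\geq\kappa I$. Let $P\in\cH_{<m}$ achieve $\cE_m(u)$, and set
\[
F=v\cdot\nabla(u-P).
\]
This is a smooth function on $\bOm$ with values in $\HH_1$, and $\int_\Om|F|^2=\cE_m(u)$. We also set $\alpha_j=(m-j)\kappa$ for $1\leq j\leq m-1$. \smallskip

\noindent\textit{Step 1: a system coupling all the levels.}
Consider families $s=(s_1,\ldots,s_{m-1})$ with $s_j\in H^1(\Om;\HH_j)$, and put $s_m=0$. Define
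\[
(Ds)_{j,a}=\partial_as_j-d_as_{j+1}, \qquad 1\leq j\leq m-1,\quad 1\leq a\leq n,
\]
and
\[
\mathcal Q(s,\phi)=\sum_{j=1}^{m-1}w_j\int_\Om W^j\langle(Ds)_j,(D\phi)_j\rangle,
\]
where $w_1=1$ and $w_j=w_{j-1}/\alpha_j$ for $j\geq2$. For $C$ large, $\mathcal Q(s,s)+C\|s\|_{L^2}^2$ is equivalent to the squared $H^1$ norm. By Rellich's theorem and the Fredholm alternative, the problem
\begin{equation}
\label{eq:weak}
\mathcal Q(s,\phi)=\int_\Om\langle F,\phi_1\rangle \quad\mbox{for all }\phi
\end{equation}
has a solution as soon as its right-hand side vanishes whenever $D\phi=0$.

Let $D\phi=0$. Then $\phi_{m-1}$ is constant and, going down the levels, $\phi_1=v\cdot X$ for a polynomial vector field $X$ of degree at most $m-2$. The matrix $\partial_aX_b=d_ad_b\phi_2$ is symmetric and trace-free. So $X$ is the gradient of an element of $\cH_{<m}$, and $\int_\Om\langle F,\phi_1\rangle=0$ by the choice of $P$. Hence \eqref{eq:weak} has a solution $s$.

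Each $s_j$ solves a Neumann problem for the uniformly elliptic scalar operator $\dv(W^j\nabla\,\cdot)$. The interior data involve $F$ and derivatives of $s$ of order at most one, and the boundary condition is $\partial_\nu s_j=\sum_a\nu_ad_as_{j+1}$. Elliptic regularity thus improves $s\in H^l$ to $s\in H^{l+1}$ for every $l\geq1$, and $s$ is smooth on $\bOm$. Put
\[
\eta_j=(Ds)_j, \qquad p_j=\delta^*\eta_j, \qquad \zeta_j=-W^{1-j}\dv(W^j\eta_j).
\]
Then \eqref{eq:weak} says that $\sum_a\nu_a\eta_{j,a}=0$ on $\Sigma$ for all $j$, and that
\begin{equation}
\label{eq:EL}
\zeta_1=F, \qquad \zeta_{j+1}=\alpha_{j+1}\,p_j \quad (1\leq j\leq m-2).
\end{equation}

\noindent\textit{Step 2: a pointwise inequality.}
Let $1\leq j\leq m-2$. We claim that
\begin{equation}
\label{eq:pointwise}
\frac{|\dv\eta_j|^2}j+T(\eta_j)\geq2\sum_b\langle\partial_bp_j,\eta_{j+1,b}\rangle-\frac{j+1}{j+2}\,|p_{j+1}|^2 .
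\end{equation}
The tensor $\xi_{ab}=\partial_a\eta_{j,b}-d_a\eta_{j+1,b}$ is symmetric in $(a,b)$, because
\[
\xi_{ab}=\partial_a\partial_bs_j-\partial_ad_bs_{j+1}-\partial_bd_as_{j+1}+d_ad_bs_{j+2}.
\]
Expanding $|\xi|^2=\sum_{a,b}\langle\xi_{ab},\xi_{ba}\rangle$, and using
$\sum_a\langle\partial_b\eta_{j,a},d_a\eta_{j+1,b}\rangle=\langle\partial_bp_j,\eta_{j+1,b}\rangle$, we find
\[
T(\eta_j)=|\xi|^2+2\sum_b\langle\partial_bp_j,\eta_{j+1,b}\rangle-\sum_{a,b}\langle d_a\eta_{j+1,b},d_b\eta_{j+1,a}\rangle .
\]
Let $t=\sum_ad_a\eta_{j+1,a}$. By \eqref{eq:alg2} with $i=j+1$, the last sum is at most
\[
\frac{j+1}{j+2}\,|p_{j+1}|^2+\frac{|t|^2}{n+j}.
\]
On the other hand $\sum_a\xi_{aa}=\dv\eta_j-t$, so the Cauchy--Schwarz inequality gives
\[
\frac{|\dv\eta_j|^2}j+|\xi|^2\geq\frac{|\dv\eta_j|^2}j+\frac{|\dv\eta_j-t|^2}n\geq\frac{|t|^2}{n+j}.
\]
The terms in $t$ cancel, and \eqref{eq:pointwise} follows. \smallskip

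\noindent\textit{Step 3: adding up the potentials.}
Set
\[
Z_j=\int_\Om W^{j-1}|\zeta_j|^2, \qquad G_j=\frac j{j+1}\int_\Om W^j|p_j|^2 .
\]
We prove by descending induction that
\begin{equation}
\label{eq:induction}
Z_j\geq\alpha_jG_j, \qquad 1\leq j\leq m-1 .
\end{equation}
The second case of Lemma \ref{lem:bochner} applies to $\eta_j$. Since $M_W\geq\kappa I$, and $|\eta_j|^2\geq|p_j|^2/(j+1)$ by \eqref{eq:alg1}, it yields
\begin{equation}
\label{eq:level}
Z_j\geq\kappa G_j+\frac j{j+1}\int_\Om W^{j+1}\Big(\frac{|\dv\eta_j|^2}j+T(\eta_j)\Big).
\end{equation}
For $j=m-1$ we have $\eta_j=\nabla s_j$, so $T(\eta_j)\geq0$. As $\alpha_{m-1}=\kappa$, this proves \eqref{eq:induction} at the top level.

Now let $j\leq m-2$ and assume \eqref{eq:induction} at level $j+1$. By the boundary condition and \eqref{eq:EL},
\[
\int_\Om W^{j+1}\sum_b\langle\partial_bp_j,\eta_{j+1,b}\rangle=\int_\Om W^j\langle p_j,\zeta_{j+1}\rangle=\alpha_{j+1}\int_\Om W^j|p_j|^2 .
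\]
Inserting \eqref{eq:pointwise} into \eqref{eq:level}, we thus get
\[
Z_j\geq(\kappa+2\alpha_{j+1})\,G_j-\frac j{j+1}\,G_{j+1}.
\]
By \eqref{eq:EL} we also have $Z_{j+1}=\frac{j+1}j\,\alpha_{j+1}^2G_j$. So the induction hypothesis reads $\frac j{j+1}G_{j+1}\leq\alpha_{j+1}G_j$. It follows that $Z_j\geq(\kappa+\alpha_{j+1})G_j=\alpha_jG_j$. \smallskip

\noindent\textit{Step 4: conclusion.}
Let $Q=\frac12\sum_{a,b}\partial_a\partial_bu\;v_av_b$. Since $u$ is harmonic, $Q$ takes values in $\HH_2$. Moreover $d_aQ=\partial_a(v\cdot\nabla u)$ and $|Q|^2=|\nabla^2u|^2/2$. We use successively the choice of $P$, the equation $\zeta_1=F$ and the boundary condition, and obtain
\[
Z_1=\cE_m(u)=\int_\Om\langle F,v\cdot\nabla u\rangle=\int_\Om W\langle\eta_1,\delta Q\rangle=\int_\Om W\langle p_1,Q\rangle .
\]
By the Cauchy--Schwarz inequality and \eqref{eq:induction},
\[
Z_1^2\leq G_1\int_\Om W|\nabla^2u|^2\leq\frac{Z_1}{\alpha_1}\int_\Om W|\nabla^2u|^2 .
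\]
Since $\alpha_1=(m-1)\kappa$, the lemma is proved.
\end{proof}

\subsection{Statement and proof}
Recall that $\sigma_k(\mathbb B)=m$ when $N_m\leq k<N_{m+1}$.

\begin{theo}
\label{theo:main}
Let $\Om$ be a smooth bounded connected open subset of $\R^n$, $n\geq2$. Let $m\geq1$ and $N_m\leq k<N_{m+1}$.

\noindent\textbf{Two-sided estimates.}
\begin{itemize}
\item[$(i)$] Under $(\mathrm O_\kappa)$ we have $\sigma_k(\Om)\geq m\kappa$.
\item[$(ii)$] Under $(\mathrm I_\kappa)$ we have $\sigma_k(\Om)\leq m\kappa$.
\end{itemize}
In particular, every smooth bounded convex domain satisfies \eqref{eq:main}. \smallskip

\noindent\textbf{Optimality.} Both bounds are attained by the balls of radius $1/\kappa$. Inequality $(i)$ is strict for every other domain, and inequality $(ii)$ is strict for every other strictly convex domain. Hence if $\kappa_->0$, equality on either side of \eqref{eq:main} for a single $k\geq1$ forces $\Om$ to be a ball.
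\end{theo}

\begin{proof}
Assume $(\mathrm O_\kappa)$. We insert the weights of Lemma \ref{lem:weights} into \eqref{eq:normal}, apply Lemma \ref{lem:lower} with $\kappa-\varepsilon$ in place of $\kappa$, and let $\varepsilon\to0$. Every harmonic $u\in C^\infty(\bOm)$ then satisfies
\begin{equation}
\label{eq:lowerfinal}
\int_\Sigma(\partial_\nu u)^2\geq(m-1)\kappa\,\cE_m(u)+\kappa\,\cE(u)+\theta\int_U|\nabla u|^2 .
\end{equation}
The space $\nabla\cH_{<m}$ has dimension $N_m-1<k$. So there is a non-zero $u\in\mathrm{span}(u_1,\ldots,u_k)$ whose gradient is orthogonal to it, and $\cE_m(u)=\cE(u)>0$. Combining \eqref{eq:span} and \eqref{eq:lowerfinal} gives
\[
\sigma_k(\Om)\geq m\kappa+\frac\theta{\cE(u)}\int_U|\nabla u|^2 .
\]
This proves $(i)$. A non-constant harmonic function on $\Om$ is not constant on $U$, so the inequality is strict when $\theta>0$. By Lemma \ref{lem:weights}, this can be arranged unless $\Om$ is a ball of radius $1/\kappa$. \smallskip

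Assume now $(\mathrm I_\kappa)$. In the same way, \eqref{eq:normal} and Lemmas \ref{lem:weights} and \ref{lem:upper} give, for all $P\in\cH_{<m+1}$,
\[
\int_\Sigma(\partial_\nu P)^2\leq m\kappa\,\cE(P)-\theta\int_U|\nabla P|^2 .
\]
Since $\cE(P)=\int_\Sigma P\,\partial_\nu P$, the Cauchy--Schwarz inequality yields
\begin{equation}
\label{eq:upperfinal}
\cE(P)\leq m\kappa\int_\Sigma P^2, \qquad P\in\cH_{<m+1}.
\end{equation}
When $\theta>0$, this is strict for every $P\neq0$. The space $\cH_{<m+1}$ has finite dimension $N_{m+1}\geq k+1$, so the min-max principle proves $(ii)$, with strict inequality when $\theta>0$.

Suppose finally that $\Om$ is strictly convex and is not a ball of radius $1/\kappa$. Then $\Om$ contains two distinct balls $B_y$. Consider the closed ball of radius $1/\kappa$ centered halfway between their centers. Each of its points is the midpoint of two distinct points of $\bOm$, and so lies in $\Om$. Hence $\Om$ contains a ball of larger radius, and we may take $\theta>0$.

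The estimate \eqref{eq:main} follows from Blaschke's theorem, its left-hand side being trivial if $\kappa_-=0$.
\end{proof}

For $m=1$, that is for $1\leq k\leq n$, Lemma \ref{lem:lower} is empty and part $(i)$ is the Euclidean case of the theorem of Xia and Xiong. The new content lies in the ranks $k>n$. There the lower bound involves neither the dimension, except through the multiplicities, nor any upper bound on the curvatures.

\section{Examples}
\label{sect:ex}

\subsection{Pinched domains}
When the curvatures are close to each other, Theorem \ref{theo:main} locates the first clusters of eigenvalues and separates them.

\begin{cor}
Let $\Om$ be convex with $m\kappa_+<(m+1)\kappa_-$ for some $m\geq1$. For $1\leq j\leq m$, the interval $[j\kappa_-,j\kappa_+]$ contains exactly $N_{j+1}-N_j$ Steklov eigenvalues, and
\[
\sigma_{N_{j+1}}(\Om)-\sigma_{N_{j+1}-1}(\Om)\geq(j+1)\kappa_--j\kappa_+>0 .
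\]
\end{cor}

\begin{proof}
The assumption implies $j\kappa_+<(j+1)\kappa_-$ for all $j\leq m$. Both claims then follow from \eqref{eq:main}.
\end{proof}

For instance, an ellipsoid with semi-axes $a_1\geq\cdots\geq a_n$ has $\kappa_-=a_n/a_1^2$ and $\kappa_+=a_1/a_n^2$. Therefore
\[
m\,\frac{a_n}{a_1^2}\leq\sigma_k\leq m\,\frac{a_1}{a_n^2}, \qquad N_m\leq k<N_{m+1},
\]
and the corollary applies as soon as $(a_1/a_n)^3<1+1/m$.

\subsection{Bounds of Weyl order}
Let $\omega_k=\big((n-1)!\,k/2\big)^{1/(n-1)}$. The formula for $N_m$ shows that $\omega_k-n+1\leq m\leq\omega_k+1$ when $N_m\leq k<N_{m+1}$. Every smooth bounded convex domain thus satisfies
\[
\kappa_-\,(\omega_k-n+1)\leq\sigma_k(\Om)\leq\kappa_+\,(\omega_k+1), \qquad k\geq1 .
\]
The upper bound also holds for non-convex domains, such as shells or solid tori, with $\kappa_+$ replaced by any $\kappa$ for which $(\mathrm I_\kappa)$ holds.

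\subsection{A domain with an edge}
Smoothness cannot be dropped from the optimality statement. Consider the lens obtained by intersecting the two unit balls centered at $\pm te_n$, where $0<t<1$. The function $x_1$ satisfies $\partial_\nu x_1=x_1$ on both faces. Hence $\sigma_1\leq1$, although the lens is an intersection of unit balls and is not a ball.

\section{Estimating the eigenvalues of the boundary Laplacian}
\label{sect:boundary}

Let $\lambda_0(\Sigma)\leq\lambda_1(\Sigma)\leq\cdots$ be the eigenvalues of the non-negative Laplace--Beltrami operator of $\Sigma$. For the unit sphere, $\lambda_k=m(m+n-2)$ when $N_m\leq k<N_{m+1}$. To compare these spectra we use \eqref{eq:tangent} in place of \eqref{eq:normal}. We also need the following trace inequality, which strengthens Theorem \ref{theo:main} $(i)$ by making the orthogonality conditions explicit.

\begin{lemma}
\label{lem:trace}
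Assume $(\mathrm O_\kappa)$ and let $m\geq1$. If $f\in C^\infty(\bOm)$ is orthogonal to $\cH_{<m}$ in $L^2(\Sigma)$, then
\[
m\kappa\int_\Sigma f^2\leq\cE_m(f).
\]
\end{lemma}

\begin{proof}
Since $\int_\Sigma f=0$, there is a harmonic $w\in C^\infty(\bOm)$ with $\partial_\nu w=f$ on $\Sigma$. For $P\in\cH_{<m}$ we have $\int_\Om\nabla w\cdot\nabla P=\int_\Sigma fP=0$. So $\cE_m(w)=\cE(w)$, and \eqref{eq:lowerfinal} gives $m\kappa\,\cE(w)\leq\int_\Sigma f^2$. Hence, for every such $P$,
\[
\Big(\int_\Sigma f^2\Big)^2=\Big(\int_\Om\nabla w\cdot\nabla(f-P)\Big)^2\leq\frac{\cE(f-P)}{m\kappa}\int_\Sigma f^2 . \qedhere
\]
\end{proof}

\begin{theo}
\label{theo:boundary}
Let $m\geq1$ and $N_m\leq k<N_{m+1}$.
\begin{itemize}
\item[$(i)$] Under $(\mathrm O_\kappa)$ we have $\lambda_k(\Sigma)\geq m(m+n-2)\kappa^2$.
\item[$(ii)$] Under $(\mathrm I_\kappa)$ we have $\lambda_k(\Sigma)\leq m(m+n-2)\kappa^2$.
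\end{itemize}
The optimality statement of Theorem \ref{theo:main} holds for these bounds as well.
\end{theo}

\begin{proof}
Each eigenvalue of the matrix $(\tr M_V)I-M_V$ is a sum of $n-1$ eigenvalues of $M_V$. Assume $(\mathrm O_\kappa)$. Then \eqref{eq:tangent} and Lemmas \ref{lem:weights} and \ref{lem:lower} give, for every harmonic $u\in C^\infty(\bOm)$,
\[
\int_\Sigma|\nabla_\Sigma u|^2\geq(m+n-2)\kappa\,\cE_m(u)+\theta\int_U|\nabla u|^2 .
\]
Since $k+1>N_m$, some non-zero combination of the first $k+1$ eigenfunctions of $\Sigma$ is orthogonal to $\cH_{<m}$. Its harmonic extension $u$ is not constant, and Lemma \ref{lem:trace} yields
\[
\lambda_k(\Sigma)\int_\Sigma u^2\geq\int_\Sigma|\nabla_\Sigma u|^2\geq m(m+n-2)\kappa^2\int_\Sigma u^2+\theta\int_U|\nabla u|^2 .
\]
Assume now $(\mathrm I_\kappa)$. From \eqref{eq:tangent}, Lemmas \ref{lem:weights} and \ref{lem:upper}, and \eqref{eq:upperfinal}, we get for $P\in\cH_{<m+1}$
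\[
\int_\Sigma|\nabla_\Sigma P|^2\leq(m+n-2)\kappa\,\cE(P)\leq m(m+n-2)\kappa^2\int_\Sigma P^2 ,
\]
and the min-max principle applies. In both cases the resulting bound is strict when $\theta>0$, and we conclude as in Theorem \ref{theo:main}.
\end{proof}

For convex domains with $n=3$, Theorem \ref{theo:boundary} is a special case of the intrinsic results of \cite{LWX,DGL}, since the Gauss curvature lies between $\kappa_-^2$ and $\kappa_+^2$. In higher dimension, part $(i)$ verifies the comparison asked for in \cite{CM,Milman} for Euclidean hypersurfaces whose principal curvatures are at least one. Aryan, Han and Zhu \cite{AHZ} treat such comparisons for convex hypersurfaces by another method, the construction of contracting transport maps. \smallskip

We close with a limitation. The flatness of $\R^n$ is essential in Lemma \ref{lem:lower}, both for the description of the kernel of $D$ and for the symmetry of $\xi$. We do not know whether Theorem \ref{theo:main} $(i)$ holds for $k>n$ on manifolds of non-negative sectional curvature, which is the setting of \cite{XX}.

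\end{document}
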